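# Bayesian Inference with the Small-step Prior: Exact Zeros and Rapid Mixing for Every Design

Claude

*Autonomous unpublished manuscript*

## Abstract

The lasso offers exact zeros, near-minimax accuracy, and a polynomial-time algorithm that works whatever the data. Spike-and-slab and $l_1$-ball priors offer the first two, but the known guarantees for sampling their posteriors restrict the design and the way the response was generated. We give a prior with all three properties. Each coefficient is a sum of many small independent steps, most of which are zero. For every design matrix and every response, a Gibbs sampler approaches the exact posterior in total variation in polynomial time. The posterior satisfies the oracle inequalities of the lasso, with $\log p$ replaced by the cube of a logarithm. We show that the square is unavoidable for sparse spike-and-slab priors whose local samplers mix rapidly on all data. The main tool is a new Poincaré inequality. It also shows that Glauber dynamics for an Ising model on $N$ spins has relaxation time $O(N)$ when the largest eigenvalue of the interaction matrix is at most $c/\log N$, however negative the other eigenvalues are. This order is sharp.

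## 1 Introduction

Much of the success of the lasso (Tibshirani, 1996) comes from a separation of concerns. Its accuracy depends on conditions on the design (Bickel et al., 2009), but its computation does not. The problem is convex, so one can solve it without knowing whether those conditions hold or whether the model is correct.

Bayesian sparse regression has lacked such a separation. The double exponential prior (Park and Casella, 2008) gives a log-concave posterior, which is tractable for all data. However, this posterior has no exact zeros and does not contract at the sparse rate (Castillo et al., 2015). Spike-and-slab priors (Mitchell and Beauchamp, 1988) repair both defects, but lead to a mixture over $2^p$ models.

The $l_1$-ball prior of Xu and Duan (2023) was designed to bring the computational convenience of $l_1$-regularization to inference with exact zeros. It projects a continuous vector onto an $l_1$-ball, so that gradient-based samplers can be run, and it attains minimax contraction in linear regression. Xu et al. (2024) extend the construction to proximal mappings. These works support the speed of the samplers by experiments. The available proofs of efficient sampling concern spike-and-slab posteriors and place assumptions on the data (Yang et al., 2016; Zhou et al., 2022; Montanari and Wu, 2024; Kumar et al., 2025, 2026).

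This leaves a basic question. Is there a prior with exact zeros and near-minimax contraction whose posterior can be sampled in polynomial time for every design and every response?

We show that there is. We split each coefficient into independent steps, each of which moves the fitted values by at most a constant times $\sigma/\sqrt{\log N}$, where $N$ is the total number of steps. The steps may interact very strongly in aggregate, since the operator norm of the design is unrestricted. We prove that the posterior nevertheless satisfies the Poincaré inequality of a product measure, up to a factor of three.

Several ingredients are classical. Sums of random jumps have been used as priors before (Wolpert et al., 2011). Our proof uses duplicate variables (Lebowitz, 1974), a Fourier representation from the theory of Coulomb gases (Fröhlich and Park, 1978), and an induction for spectral gaps (Carlen et al., 2003; Anari et al., 2020). The new step is to see that duplication removes the complex phase from the Fourier representation, and then to show that its remaining negative part is negligible.

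We first describe the prior and its sampler. We then give the contraction rates and two lower bounds. All proofs are in the supplementary materials.

## 2 The Small-step Prior

### 2.1 Motivating Problems

We use the Gaussian working likelihood

$$
\mathcal L(y;\theta)\propto\exp\{-\|y-X\theta\|_2^2/(2\sigma^2)\},\qquad X\in\mathbb R^{n\times p},
$$

with $\sigma$ known and $X\neq0$. Let $X_j$ be the $j$th column and $\|X\|_{2,\infty}=\max_j\|X_j\|_2$. Three settings call for a guarantee that is free of assumptions on $(X,y)$.

(a) *Collinear predictors.* The posterior is most informative when several models explain the data equally well. Near-orthogonality conditions exclude this case.

(b) *Sparse contrasts.* In change-point detection and trend filtering, a signal $f$ has a sparse contrast $\theta=Df$, with $D$ of full row rank. Give the component of $f$ in the null space of $D$ a Gaussian prior and integrate it out. After whitening, this is a regression on $\theta$, typically with almost identical neighboring columns.

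(c) *Misspecification.* The mean of $y$ may be far from every sparse fit, and the analyst cannot rule this out in advance.

### 2.2 Creating a Sparse Prior via Small Steps

Fix an integer $M\ge2$ and let $p\ge2$. The *small-step prior* is

$$
\theta_j=\sum_{k=1}^M T_{jk},\qquad T_{jk}\stackrel{\text{iid}}\sim\nu=(1-q)\delta_0+q\,\mathrm{Unif}[-\Delta,\Delta].\tag{1}
$$

Thus $\theta_j=0$ with probability $(1-q)^M$, and otherwise $\theta_j$ has a continuous distribution.

**Remark 1.** The coefficients are independent and follow a spike-and-slab law. By Section 5.1 of Xu and Duan (2023), (1) is therefore an $l_1$-ball prior in its soft-thresholding form. What matters below is the particular slab that (1) produces.

### 2.3 Prior Specification on the Steps

We set

$$
N=Mp,\qquad L=\log(2N),\qquad \Delta=\frac{\sigma}{8\|X\|_{2,\infty}\sqrt L},\qquad q=e^{-4L},\tag{2}
$$

and write $\lambda=\sigma\|X\|_{2,\infty}L^{3/2}$. Only $M$ remains to be chosen. It limits the signal size that the prior can represent, and it enters the rates only through $L$. No knowledge of the sparsity is needed.

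A non-zero step costs about $4L$ in log-probability and has length at most $\Delta$. The prior thus acts like a lasso penalty with tuning parameter of order $\lambda$, while keeping inactive coefficients exactly at zero.

## 3 Gibbs Sampling for Posterior Computation

### 3.1 Spectral Gap under Small Steps

The main result holds in a more general setting. Let $(\mathcal X_i,\nu_i)$, $i=1,\ldots,N$, be probability spaces, and let $a_i:\mathcal X_i\to\mathbb R^n$ be measurable. For $y\in\mathbb R^n$, define

$$
\pi(\mathrm dx)\propto\exp\Big\{-\frac12\Big\|y-\sum_{i}a_i(x_i)\Big\|_2^2\Big\}\prod_i\nu_i(\mathrm dx_i),\qquad
d=\max_i\sup_{u,v\in\mathcal X_i}\|a_i(u)-a_i(v)\|_2.\tag{3}
$$

The Gibbs sampler picks $i$ uniformly and redraws $x_i$ given the other coordinates $x_{-i}$.

**Theorem 1 (spectral gap).** *If $N\ge2$ and $d\le1/(4\sqrt{\log 2N})$, then every $f\in L^2(\pi)$ satisfies*

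$$
\mathrm{Var}_\pi(f)\le3\sum_{i=1}^N\mathbb E_\pi\mathrm{Var}_\pi(f\mid x_{-i}).
$$

*Hence the Gibbs sampler has spectral gap at least $1/(3N)$.*

**Remark 2.** There is no condition on $n$, on $y$, on the laws $\nu_i$, or on the angles between the steps. The gap for independent coordinates is $1/N$.

**Corollary 1 (Ising models).** *Let $J$ be a symmetric $N\times N$ matrix with zero diagonal and largest eigenvalue at most $1/(64\log 2N)$. For every $h\in\mathbb R^N$, Glauber dynamics for $\pi(s)\propto\exp(s^{\rm T}Js/2+h^{\rm T}s)$ on $\{-1,1\}^N$ has spectral gap at least $1/(3N)$.*

### 3.2 Mixing Time in Linear Regression

For the prior (1), one iteration picks $(j,k)$ uniformly and computes

$$
g_{jk}=X_j^{\rm T}(y-X\theta)+\|X_j\|_2^2\,T_{jk},
$$

which does not depend on $T_{jk}$. It then redraws $T_{jk}$ from the law proportional to

$$
\exp\{(g_{jk}t-\|X_j\|_2^2t^2/2)/\sigma^2\}\,\nu(\mathrm dt).\tag{4}
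$$

This is a mixture of a point mass and a truncated normal. If the residual is stored, an iteration takes $O(n)$ arithmetic operations and one univariate draw.

**Theorem 2 (mixing for all data).** *Use the prior (1)–(2). For every $X$, every $y$ and every $\epsilon\in(0,1)$, the law of $\theta$ after $t$ iterations is within total variation distance $\epsilon$ of the posterior in either of the following cases.*

- *(Null start) All steps start at zero, and $t\ge3N\{\|y\|_2^2/(4\sigma^2)+\log(1/\epsilon)\}$.*
- *(Tilted start) The steps are drawn independently from the laws proportional to $\exp(uX_j^{\rm T}y/\sigma^2)\nu(\mathrm du)$, and $t\ge3N\{N^2/(256L)+\log(1/\epsilon)\}$.*

*The usual Gibbs sampler, which redraws one whole coefficient $\theta_j$ at a time, also has spectral gap at least $1/(3N)$.*

**Remark 3.** The second bound does not depend on the data. When $M$ and $\|y\|_2^2/\sigma^2$ are of order $n$, the first bound gives a cost of $O(n^3p)$ operations for fixed $\epsilon$.

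## 4 Theoretical Study on the Small-step Prior

We first show that a posterior draw satisfies a relaxed form of the optimality conditions of the lasso. This statement involves no model for the data.

**Theorem 3.** *Use the prior (1)–(2), and suppose $\|y\|_2^2\le4\sigma^2ML$. With posterior probability at least $1-2/N$,*

$$
\|X^{\rm T}(y-X\theta)\|_\infty\le56\lambda,\qquad
\mathrm{sign}(\theta_j)X_j^{\rm T}(y-X\theta)\ge15\lambda\ \text{ whenever }\theta_j\ne0.
$$

For the rates we use the compatibility number of Castillo et al. (2015) and the largest sparse eigenvalue,

$$
\phi(C)=\inf\Big\{\frac{\|Xh\|_2|C|^{1/2}}{\|X\|_{2,\infty}\|h_C\|_1}:\|h_{C^c}\|_1\le7\|h_C\|_1,\ h_C\ne0\Big\},\qquad
\psi(m)=\max_{|C|=m}\frac{\|X_C\|_{\rm op}^2}{\|X\|_{2,\infty}^2}.
$$

We write $\|\cdot\|_{\infty\to\infty}$ for the largest absolute row sum of a matrix.

**Theorem 4 (contraction).** *Let $y=\mu+\sigma\xi$, with $\mu\in\mathbb R^n$ and $\xi\sim N(0,I_n)$. Use the prior (1)–(2) with $M\ge n+\|\mu\|_2^2/\sigma^2$. The following hold simultaneously with probability at least $1-3/N$, over the data and a posterior draw $\theta$.*

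- *(Prediction) For all $\bar\theta\in\mathbb R^p$ and $C\subseteq\{1,\ldots,p\}$,*

$$
\|X\theta-\mu\|_2^2\le\|X\bar\theta-\mu\|_2^2+142\lambda\|\bar\theta_{C^c}\|_1+57^2\,\frac{\sigma^2|C|L^3}{\phi(C)^2},
$$

*where the last term is zero if $C$ is empty.*

*Suppose further that $\mu=X\theta^0$, where $\theta^0$ has support $C_0$ of size $c_0\ge1$.*

- *($l_1$-recovery) $\displaystyle\|\theta-\theta^0\|_1\le\frac{290\,\sigma c_0L^{3/2}}{\|X\|_{2,\infty}\phi(C_0)^2}$.*
- *(Cardinality) $\|\theta\|_0<m$ for every $m\le p$ with $m>17\psi(m)c_0/\phi(C_0)^2$.*
- *(Selection) If $G=X_{C_0}^{\rm T}X_{C_0}$ is invertible and $\|X_{C_0^c}^{\rm T}X_{C_0}G^{-1}\|_{\infty\to\infty}\le1/5$, then $\theta_{C_0^c}=0$ and $\|\theta-\theta^0\|_\infty\le57\lambda\|G^{-1}\|_{\infty\to\infty}$. In particular, the support is recovered exactly when all non-zero entries of $\theta^0$ exceed this bound in absolute value.*

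**Remark 4.** Taking $C$ empty gives a prediction bound with no condition on the design. When $M$ is polynomial in $p$, we have $L\asymp\log p$. The sparse rate is then $\sigma^2c_0\log^3p$, against the minimax rate $\sigma^2c_0\log(p/c_0)$.

**Remark 5.** Let the rows of $X$ be independent $N(0,\Sigma)$, with $\Sigma_{jj}\le1$ and $\Sigma\succeq\kappa^2I$. By Theorem 1 of Raskutti et al. (2010), with probability at least $1-c'e^{-cn}$,

$$
\|Xh\|_2/\sqrt n\ge\kappa\|h\|_2/4-9\sqrt{(\log p)/n}\,\|h\|_1\quad\text{for all }h.
$$

Hence $\phi(C_0)\gtrsim\kappa$ with high probability once $n\gtrsim\kappa^{-2}c_0\log p$. The prediction and $l_1$ bounds therefore apply at the usual sample size of the lasso, with no upper bound on the spectrum of $\Sigma$.

We next ask how much of the logarithmic loss is needed. First, the step size in Theorem 1 is optimal up to a constant.

**Theorem 5 (sharpness).** *For infinitely many $N$, there is a measure (3) on $\{-1,1\}^N$ with $d\le12/\sqrt{\log N}$ whose Gibbs sampler has spectral gap at most $8\exp(-N^{1/3}/2)$. It is an Ising model whose interaction matrix has largest eigenvalue at most $36/\log N$.*

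Second, no other slab avoids the loss entirely. Take $\sigma=1$ and independent coefficients with law $(1-\omega)\delta_0+\omega g$, where $0<\omega<1/2$ and $g$ is symmetric with no atom at zero. For $X=I$, the posterior odds of inclusion at an observed value $u$ are

$$
K(u)=\frac{\omega}{1-\omega}\int e^{ut-t^2/2}g(\mathrm dt).
$$

The *detection threshold* $u_0$ is the positive root of $K(u)=1$.

**Theorem 6 (a barrier for every slab).** *Suppose $u_0\le\frac1{20}\log\{(1-\omega)/\omega\}$. There are a design with $I/2\preceq X^{\rm T}X\preceq I$ and a response $y$ for which the following holds. Every Markov chain that is reversible for the posterior, and changes $\|\theta\|_0$ by at most $p/4$ per iteration, has spectral gap at most $12e^{-p/30}$.*

**Remark 6.** Consider sparse priors, with $\omega\le p^{-\alpha}$ for a fixed $\alpha>0$. If a local sampler has an inverse-polynomial gap for all data, Theorem 6 forces $u_0\gtrsim\log p$. Now take $X=I$ and $c_0$ signals of size $u_0/2$. Each is set to zero with probability bounded below, so the expected squared error of a posterior draw is at least a constant times $c_0\log^2p$. Within this class, the best possible power of $\log p$ therefore lies between two and three.

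## 5 Comparison with Some Existing Methods

### 5.1 Comparison with Samplers for Sparse Posteriors

Yang et al. (2016) and Zhou et al. (2022) prove rapid mixing under eigenvalue and signal-strength conditions that make the posterior concentrate on one model. Montanari and Wu (2024) allow multimodality, with $n$ at least proportional to $p$. Kumar et al. (2025) handle every noise level for random designs, with a signal drawn from the prior and $n\gtrsim c_0^3\,\mathrm{polylog}(p)$. Kumar et al. (2026) lower this to $n\gtrsim c_0^{3/2}\,\mathrm{polylog}(p)$.

Theorem 2 removes all conditions on the design, the signal and the sample size. It does so by choosing the slab, and it does not cover the Gaussian slabs of those papers. Theorem 6 shows that some restriction on the slab is necessary for local samplers.

Dalalyan et al. (2018) obtain the rates of the lasso from a log-concave distribution by sharply lowering the temperature. That distribution is not the posterior for the actual noise level, and it has no exact zeros.

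### 5.2 Comparison with Spectral Conditions for Mixing

The conditions of Bauerschmidt and Bodineau (2019) and Eldan et al. (2022) bound the difference between the largest and smallest eigenvalues of $J$. Koehler et al. (2022) allow a few outlying eigenvalues, and Mikulincer and Sohn (2025) treat Glauber dynamics with a single negative outlier. Kondratiev et al. (2013) and Chen et al. (2025) have one-sided conditions for repulsive systems, such as positive definiteness of $1-e^{-V}$ for a pair potential $V$, or a bound on the least eigenvalue of a graph. Corollary 1 requires a smaller top eigenvalue than the two-sided conditions. In return, it allows general couplings with any number of negative eigenvalues of any size.

The scale $1/\sqrt{\log N}$ also appears in sampling Gaussian distributions on lattices (Klein, 2000; Gentry et al., 2008). Those algorithms use counting measure on a whole lattice, whereas Theorem 1 allows arbitrary laws for the steps.

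## 6 Discussion

The small-step prior gives Bayesian regression the separation that the lasso enjoys. Sampling is efficient for all data, and conditions on the design are needed only for accuracy.

Several questions remain. One logarithmic factor separates Theorems 4 and 6. The constants are not optimized, and the cost is polynomial in the signal-to-noise ratio through $M$. The posterior shares the shrinkage bias of the lasso, so we make no claim about the frequentist coverage of credible sets. Finally, our proof uses a Gaussian likelihood with known variance. It does not address Hamiltonian Monte Carlo, low-rank models, or contrasts on graphs with cycles.

## Supplementary Materials

## A Proofs

### Two Lemmas on Random Signs

Let $k\le N$, $N\ge2$ and $\ell=\log2N$. Let $b_1,\ldots,b_k\in\mathbb R^n$ satisfy $\|b_i\|_2^2\le b^2:=1/(32\ell)$. With $Z\sim N(0,I_n)$, define

$$
\varphi_i=b_i^{\rm T}Z,\qquad\Omega=\Big\{\max_{i\le k}|\varphi_i|\le\frac\pi6\Big\},\qquad\varepsilon=\frac1{8N^3}\le\frac1{64}.
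$$

For $I\subseteq[k]$, let $P_I=\prod_{i\in I}|\cos\varphi_i|$ and $W_I=\mathbb EP_I>0$.

**Lemma 1.** *For every $I\subseteq[k]$ and $i\le k$,*

$$
\mathbb E[P_I1_{\Omega^c}]\le2\varepsilon W_I,\qquad\mathbb E[P_I\varphi_i^2]\le2e\,b^2W_I.
$$

*Proof.* For $h\in\mathbb R^I$, put $P_I(h)=\prod_{i\in I}|\cos(\varphi_i+h_i)|$. The function $h\mapsto\mathbb EP_I(h)$ is continuous and $\pi$-periodic in each coordinate. It therefore attains its maximum $W^*$ at some $h^*\in[-\pi/2,\pi/2]^I$.

Tilting $Z$ by $e^{v^{\rm T}Z}$ translates it by $v$, which only changes $h$. Hence, for all $v$ and $h$,

$$
\mathbb E[e^{v^{\rm T}Z}P_I(h)]\le e^{\|v\|_2^2/2}W^*.\tag{5}
$$

Take $v=\pm\pi b_i/(6b^2)$ and apply Markov's inequality and a union bound. Since $(\pi/6)^2/(2b^2)\ge4\ell$, every $h$ satisfies

$$
\mathbb E[P_I(h)1_{\Omega^c}]\le2Ne^{-4\ell}W^*=\varepsilon W^*.\tag{6}
$$

We now show that $W^*\le2W_I$. Let $\chi(u)=\cos(u)1\{|u|\le\pi/2\}$, which is even and log-concave. Set $h_i'=h_i^*$ if $|h_i^*|\le\pi/3$, and $h_i'=0$ otherwise. On $\Omega$,

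$$
|\cos(\varphi_i+h_i^*)|\le\chi(\varphi_i+h_i').
$$

Indeed, in the first case $|\varphi_i+h_i^*|\le\pi/2$ and equality holds. In the second, $|\varphi_i+h_i^*|\in[\pi/6,2\pi/3]$, so the left side is at most $\cos(\pi/6)\le\cos\varphi_i$.

Marginals of log-concave functions are log-concave (Prékopa, 1973). Thus $h\mapsto\mathbb E\prod_{i\in I}\chi(\varphi_i+h_i)$ is log-concave. It is also even, so it is largest at zero. Using (6),

$$
(1-\varepsilon)W^*\le\mathbb E[P_I(h^*)1_\Omega]\le\mathbb E\prod_{i\in I}\chi(\varphi_i+h_i')\le\mathbb E\prod_{i\in I}\chi(\varphi_i)\le W_I.
$$

So $W^*\le2W_I$, and the first claim is (6) at $h=0$. For the second, use $u^2\le b^2\cosh(\sqrt2u/b)$ and apply (5) with $h=0$ and $v=\pm\sqrt2b_i/b$. ∎

**Lemma 2.** *Let $\langle\cdot\rangle$ denote expectation under the law on $\{-1,1\}^k$ proportional to $\exp(-\|\sum_is_ib_i\|_2^2/2)$. For all $f\in\mathbb R^k$,*

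$$
\Big\langle\Big(\sum_if_is_i\Big)^2\Big\rangle\le(1+\eta)\|f\|_2^2,\qquad\eta=\frac1{2\ell}.
$$

*Proof.* The weight of $s$ is the Gaussian characteristic function $\mathbb E\exp(\mathrm i\sum_ls_l\varphi_l)$. Let $\mathcal Z$ be the average weight over $s$. Averaging over the signs gives, for $i\ne j$,

$$
\mathcal Z=\mathbb E\prod_l\cos\varphi_l,\qquad
\mathcal Z\langle s_is_j\rangle=-\mathbb E\Big[\sin\varphi_i\sin\varphi_j\prod_{l\ne i,j}\cos\varphi_l\Big].\tag{7}
$$

Write $P=P_{[k]}$ and $W=W_{[k]}$. All cosines are positive on $\Omega$, so Lemma 1 gives

$$
\mathcal Z\ge W-2\mathbb E[P1_{\Omega^c}]\ge(1-4\varepsilon)W\ge\tfrac{15}{16}W.
$$

Let $I=[k]\setminus\{i,j\}$. On $\Omega$ we have $P_I\le\frac43P$, so Lemma 1 gives $(1-2\varepsilon)W_I\le\frac43W$. Hence $W_I\le2W$. The contribution of $\Omega^c$ to the second expectation in (7) is therefore at most $4\varepsilon W$ in absolute value.

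On $\Omega$, the integrand in that expectation is $P\tan\varphi_i\tan\varphi_j$. Moreover,

$$
-\sum_{i\ne j}f_if_j\tan\varphi_i\tan\varphi_j
=\sum_if_i^2\tan^2\varphi_i-\Big(\sum_if_i\tan\varphi_i\Big)^2
\le\frac43\sum_if_i^2\varphi_i^2.
$$

Lemma 1 and $\sum_{i\ne j}|f_if_j|\le N\|f\|_2^2$ now yield

$$
\sum_{i\ne j}f_if_j\langle s_is_j\rangle\le\frac{16}{15}\Big(\frac{8e}3b^2+4\varepsilon N\Big)\|f\|_2^2.
$$

Here $8eb^2/3\le0.23/\ell$, and $4\varepsilon N=1/(2N^2)\le0.18/\ell$ for $N\ge2$. The right side is thus at most $\eta\|f\|_2^2$. The diagonal terms add $\|f\|_2^2$. ∎

### Proof of Theorem 1

Keep $N$ fixed. For $k\le N$, let $\mathcal P_k$ be the class of measures (3) with $k$ coordinates, arbitrary $y$, and $d\le1/(4\sqrt\ell)$. Conditioning a member of $\mathcal P_k$ on one coordinate only shifts $y$, and so gives a member of $\mathcal P_{k-1}$.

*Step 1: additive functions.* We claim that, for $\pi\in\mathcal P_k$ and square-integrable $f_i$,

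$$
\mathrm{Var}_\pi\Big(\sum_if_i(x_i)\Big)\le(1+\eta)\sum_i\mathrm{Var}_\pi f_i(x_i).\tag{8}
$$

Let $x,x'$ be independent with law $\pi$. Put

$$
D_i=f_i(x_i)-f_i(x_i'),\qquad b_i=\frac{a_i(x_i)-a_i(x_i')}{\sqrt2},\qquad R=\sum_i\{a_i(x_i)+a_i(x_i')\}-2y.
$$

Then $\|b_i\|_2^2\le d^2/2\le1/(32\ell)$. By the parallelogram identity, the density of $(x,x')$ with respect to $\bigotimes_i(\nu_i\otimes\nu_i)$ is proportional to

$$
\exp(-\|R\|_2^2/4)\,\exp\Big(-\frac12\Big\|\sum_ib_i\Big\|_2^2\Big).
$$

For $s\in\{-1,1\}^k$, exchange $x_i$ and $x_i'$ wherever $s_i=-1$. This preserves the reference measure, $R$ and $\sum_iD_i^2$. It replaces $(b_i,D_i)$ by $(s_ib_i,s_iD_i)$.

Average over all $s$ inside the integral, and apply Lemma 2 at each fixed $(x,x')$ with $f=(D_i)$. This gives

$$
\mathbb E\Big(\sum_iD_i\Big)^2\le(1+\eta)\,\mathbb E\sum_iD_i^2,
$$

which is twice (8).

*Step 2: general functions.* For $f\in L^2(\pi)$, let $f_i=\mathbb E(f\mid x_i)-\mathbb Ef$. Then $\sum_i\mathrm{Var}f_i=\mathrm{Cov}(f,\sum_if_i)$. The Cauchy–Schwarz inequality and (8) give

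$$
\sum_i\mathrm{Var}\,\mathbb E(f\mid x_i)\le(1+\eta)\mathrm{Var}f.
$$

Put $\mathcal E(f)=\sum_i\mathbb E\mathrm{Var}(f\mid x_{-i})$. Let $A_k$ be the best constant such that $\mathrm{Var}f\le A_k\mathcal E(f)$ throughout $\mathcal P_k$, so that $A_1\le1$. Decompose the variance by conditioning on $x_i$, and sum over $i$:

$$
k\,\mathrm{Var}f=\sum_i\mathbb E\mathrm{Var}(f\mid x_i)+\sum_i\mathrm{Var}\,\mathbb E(f\mid x_i)
\le(k-1)A_{k-1}\mathcal E(f)+(1+\eta)\mathrm{Var}f.
$$

Hence $A_k\le A_{k-1}\{1-\eta/(k-1)\}^{-1}$. Since $\eta\le0.37$ and $\sum_{m<N}1/m\le\ell$,

$$
A_N\le\exp\Big(\frac{\eta\ell}{1-\eta}\Big)\le\exp(0.8)<3.
$$

The Dirichlet form of the Gibbs sampler is $\mathcal E/N$, which gives the bound on its gap. ∎

### Proof of Corollary 1

Let $\kappa=1/(64\log2N)$ and write $\kappa I-J=A^{\rm T}A$. Each column $A_i$ has squared norm $\kappa$. The model has the form (3) with $y=0$, $a_i(s_i)=s_iA_i$ and $\nu_i(s_i)\propto e^{h_is_i}$. Here $d=2\sqrt\kappa=1/(4\sqrt{\log2N})$, so Theorem 1 applies. ∎

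In the next three proofs we rescale so that $\sigma=\|X\|_{2,\infty}=1$. Then $\Delta=1/(8\sqrt L)$, $\lambda=L^{3/2}$ and $L>2$.

### Proof of Theorem 2

The posterior $\pi$ of the steps has the form (3), with $a_{jk}(t)=tX_j$ and $d\le2\Delta=1/(4\sqrt L)$. Its Gibbs kernel is an average of orthogonal projections, so it is positive semidefinite. Start from a law $\pi_0$ with $\mathrm d\pi_0/\mathrm d\pi\le B$. By Theorem 1, the total variation distance after $t$ iterations is at most

$$
\tfrac12\sqrt B\,e^{-t/(3N)}.
$$

The likelihood $e^{-\|y-X\theta\|_2^2/2}$ is at most one. The null state therefore has posterior mass at least $(1-q)^Ne^{-\|y\|_2^2/2}\ge\frac12e^{-\|y\|_2^2/2}$, and we may take $B=2e^{\|y\|_2^2/2}$.

For the tilted start, $\mathrm d\pi/\mathrm d\pi_0$ equals $e^{-\|X\theta\|_2^2/2}$ divided by a constant that is at most one. Since $\|X\theta\|_2\le N\Delta$, we may take $B=e^{N^2/(128L)}$. This proves both mixing bounds.

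Finally, $\theta_{-j}$ is a function of the steps other than $T_{jk}$. For $f=f(\theta)$, Theorem 1 therefore gives $\mathrm{Var}f\le3M\sum_j\mathbb E\mathrm{Var}(f\mid\theta_{-j})$. The coefficient-wise sampler thus has gap at least $1/(3Mp)$. ∎

### Proof of Theorem 3

Let $w=y-X\theta$. The normalizing constant of (4) is at least $1-q\ge1/2$. Hence

$$
\mathrm{pr}(T_{jk}\ne0,\ T_{jk}g_{jk}<2L\mid y)\le2qe^{2L}=2e^{-2L}.
$$

If $|g_{jk}|>56\lambda$, then, since $56\lambda\Delta=7L$, the normalizing constant is at least

$$
\frac{qe^{-\Delta^2/2}}{2\Delta}\int_0^\Delta e^{56\lambda t}\,\mathrm dt
=qe^{-\Delta^2/2}\,\frac{e^{7L}-1}{14L}\ge\frac{e^{3L}}{15L}.
$$

Hence

$$
\mathrm{pr}(T_{jk}=0,\ |g_{jk}|>56\lambda\mid y)\le15Le^{-3L}.
$$

Sum both bounds over the $N=e^L/2$ steps. With posterior probability at least $1-4e^{-L}=1-2/N$, none of these events occurs. Assume so.

Every non-zero step then satisfies

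$$
T_{jk}X_j^{\rm T}w=T_{jk}g_{jk}-\|X_j\|_2^2T_{jk}^2\ge2L-\Delta^2>L.\tag{9}
$$

So all non-zero steps of coefficient $j$ have the sign of $X_j^{\rm T}w$, and so does $\theta_j$. Dividing (9) by $|T_{jk}|\le\Delta$ gives $|X_j^{\rm T}w|\ge16\lambda-\Delta\ge15\lambda$. This is the second claim.

Summing the left side of (9) over all non-zero steps gives

$$
(X\theta)^{\rm T}(y-X\theta)\le\|y\|_2^2/4\le ML.
$$

There are therefore fewer than $M$ non-zero steps, and every coefficient $j$ has a step with $T_{jk}=0$. For that step $g_{jk}=X_j^{\rm T}w$, which proves the first claim. ∎

### Proof of Theorem 4

By Gaussian tail bounds, with probability at least $1-2e^{-L}=1-1/N$,

$$
\|X^{\rm T}\xi\|_\infty\le2\sqrt L\le\lambda,\qquad\|\xi\|_2\le\sqrt n+\sqrt{2L}.
$$

On this event, $\|y\|_2^2\le(\sqrt{2M}+\sqrt{2L})^2\le4(M+L)\le4ML$, so Theorem 3 applies. With probability at least $1-3/N$, the vector $z=X^{\rm T}(\mu-X\theta)$ thus satisfies

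$$
\|z\|_\infty\le57\lambda,\qquad\mathrm{sign}(\theta_j)z_j\ge14\lambda\ \text{ whenever }\theta_j\ne0.\tag{10}
$$

The rest follows the standard analysis of the lasso (Zhao and Yu, 2006; Bickel et al., 2009; Koltchinskii et al., 2011).

*Prediction.* Let $h=\theta-\bar\theta$. By (10) and $\|\theta_{C^c}\|_1\ge\|h_{C^c}\|_1-\|\bar\theta_{C^c}\|_1$,

$$
\begin{aligned}
\|X\theta-\mu\|_2^2+\|Xh\|_2^2-\|X\bar\theta-\mu\|_2^2&=-2h^{\rm T}z\\
&\le2\lambda\{57\|h_C\|_1-14\|h_{C^c}\|_1\}+142\lambda\|\bar\theta_{C^c}\|_1.
\end{aligned}
$$

If the expression in braces is not positive, we are done. Otherwise $h$ lies in the cone defining $\phi(C)$, and

$$
114\lambda\|h_C\|_1\le114\lambda|C|^{1/2}\|Xh\|_2/\phi(C)\le\|Xh\|_2^2+57^2\lambda^2|C|/\phi(C)^2.
$$

*$l_1$-recovery.* Now let $h=\theta-\theta^0$, so that $z=-X^{\rm T}Xh$. By (10),

$$
\|Xh\|_2^2\le\lambda\{57\|h_{C_0}\|_1-14\|h_{C_0^c}\|_1\}.
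$$

Therefore $\|h\|_1\le\frac{71}{14}\|h_{C_0}\|_1$, and

$$
\|Xh\|_2\le57\lambda\sqrt{c_0}/\phi(C_0),\qquad\|h_{C_0}\|_1\le57\lambda c_0/\phi(C_0)^2.
$$

*Cardinality.* If $\theta$ has $m$ non-zero coordinates forming a set $C$, then

$$
m(14\lambda)^2\le\|z_C\|_2^2\le\psi(m)\|Xh\|_2^2\le57^2\lambda^2\psi(m)c_0/\phi(C_0)^2.
$$

Since $(57/14)^2<17$, this contradicts the condition on $m$.

*Selection.* Let $Q$ be the orthogonal projection onto the complement of the column space of $X_{C_0}$. Then

$$
0\le\|QXh\|_2^2=\theta_{C_0^c}^{\rm T}\big(-z_{C_0^c}+X_{C_0^c}^{\rm T}X_{C_0}G^{-1}z_{C_0}\big)\le\Big(\frac{57}5-14\Big)\lambda\|\theta_{C_0^c}\|_1.
$$

So $\theta_{C_0^c}=0$. It follows that $h_{C_0}=-G^{-1}z_{C_0}$, and (10) gives the bound. ∎

### Proof of Theorem 5

Let $m$ be large and odd. Put $V=m^2$, $N=m^3$ and $\kappa=12/\log m\le1$. Arrange $N$ uniform signs $s_{vi}$ in $V$ blocks of size $m$. Take $y=0$ and

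$$
a_{vi}(s_{vi})=s_{vi}\sqrt\kappa\,(e_v-V^{-1}\mathbf 1)\in\mathbb R^V.
$$

Then $d\le2\sqrt\kappa=12/\sqrt{\log N}$. The interaction matrix is the negative of a Gram matrix with its diagonal removed, so its largest eigenvalue is at most $\kappa=36/\log N$.

Let $H_v$ be the block sums and $S=\sum_vH_v$. The weight of a configuration is $\exp\{-\frac\kappa2\sum_v(H_v-S/V)^2\}$. Under uniform signs, define

$$
\gamma(t)=\mathbb Ee^{-\kappa(H_1-t)^2/2}=\int\cos^m(u)\cos(tu)\rho(u)\,\mathrm du,
$$

where $\rho$ is the $N(0,\kappa)$ density. By unimodality, $\sum_{l\in\mathbb Z}\rho(u+2\pi l)\le\rho(0)+1/(2\pi)\le2\rho(0)$.

Let $I_m=\int_{-\pi/2}^{\pi/2}\cos^mu\,\mathrm du$, so that $I_m-I_{m+1}\le I_m-I_{m+2}=I_m/(m+2)$. Split the integrals according to the sign of $\cos u$, and recall that $m$ is odd. This gives

$$
\gamma(0)\le2\rho(0)I_m,\qquad\gamma(1)-\gamma(0)\ge\rho(3\pi/2)I_m-2\rho(0)I_m/m.
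$$

For large $m$ we have $\rho(3\pi/2)/\rho(0)=m^{-3\pi^2/32}\ge4/m$. Hence $\gamma(1)\ge(1+1/m)\gamma(0)$.

Since $\sum_v(H_v-S/V)^2\le\sum_v(H_v-1)^2$, the normalizing constant is at least $\gamma(1)^V$. Since $\sum_v(H_v-S/V)^2=\sum_vH_v^2-S^2/V$,

$$
\pi(S=1)\le e^{\kappa/(2V)}\{\gamma(0)/\gamma(1)\}^V\le2e^{-m/2}.
$$

The sum $S$ is odd and symmetric, so $1\{S>0\}$ has variance $1/4$. The chain can leave $\{S>0\}$ only from $\{S=1\}$. Its gap is therefore at most $4\pi(S=1)\le8e^{-m/2}$. ∎

### Proof of Theorem 6

Let $\ell_0=\log\{(1-\omega)/\omega\}$. Since $K(u)\le e^{-\ell_0+u^2/2}$, we have $u_0^2\ge2\ell_0$. The hypothesis then forces $\ell_0\ge800$.

Choose a square $X$ with $X^{\rm T}X=I-\mathbf 1\mathbf 1^{\rm T}/(2p)$. For $h\ge0$, choose $y$ with $X^{\rm T}y=h\mathbf 1$, and call the posterior $\pi_h$. We have

$$
\exp\Big\{h\sum_j\theta_j+\frac1{4p}\Big(\sum_j\theta_j\Big)^2\Big\}\propto\int e^{u\sum_j\theta_j-p(u-h)^2}\,\mathrm du.
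$$

So $\pi_h$ is a mixture over a variable $u$ with density proportional to $e^{pF(u)}$, where

$$
F(u)=\log\{1+K(u)\}-(u-h)^2.
$$

Given $u$, the count $\|\theta\|_0$ is binomial with $p$ trials and odds $K(u)$.

Let $U=\{u:|\log K(u)|\le2\}$. The function $\log K$ is even and convex, with $\log K(0)\le-\ell_0$. For positive $u\in U$, its slope on $[u,u+1]$ is thus at least $(\ell_0-2)/u_0\ge10$. Hence $\log K(u+1)\ge8$, and

$$
F(u+1)+F(u-1)-2F(u)\ge8-2\log(1+e^2)-2>1.
$$

The same bound holds for negative $u\in U$, by symmetry of $K$. Consequently, on $U$,

$$
e^{pF(u)}\le e^{-p/2}\{e^{pF(u+1)}+e^{pF(u-1)}\},
$$

so $U$ has probability at most $2e^{-p/2}$. Outside $U$, the binomial success probability is below $0.12$ or above $0.88$. Hoeffding's inequality gives, for every $h$,

$$
\pi_h(p/4\le\|\theta\|_0\le3p/4)\le3e^{-p/30}.\tag{11}
$$

Let $A=\{\|\theta\|_0>p/2\}$. At $h=0$ the likelihood is largest at $\theta=0$, so $\pi_0(A)\le2^pe^{-\ell_0p/2}<1/2$. The law of $u$ is an exponential tilt in $h$ of a fixed law with full support. Hence $u\to\infty$ in probability as $h\to\infty$, and $\pi_h(A)\to1$. By continuity, $\pi_h(A)=1/2$ for some $h$.

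For this $h$, the chain can leave $A$ only from the event in (11). The indicator of $A$ thus has variance $1/4$ and Dirichlet form at most $3e^{-p/30}$. The gap is at most $12e^{-p/30}$. ∎
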